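\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Einstein manifolds and expanding Ricci solitons\\ with cocompact symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\n}{\lie{n}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}

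\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Einstein manifold of negative scalar curvature on which a connected Lie group acts isometrically with compact quotient is the Riemannian product of an Einstein solvmanifold and a compact Einstein manifold, as conjectured by B\"ohm and Lafuente. No assumption is made on the group or on its orbits. The splitting holds more generally for expanding Ricci solitons, gradient or not. The proof is based on the moment map description of the Ricci operator of a nilpotent Lie algebra, and on a constraint on the traces of derivations.

As an application, we show that every closed Einstein manifold of negative scalar curvature is finitely covered by the product of a locally symmetric space and a manifold whose universal cover has discrete isometry group.
\end{abstract}

Complete Einstein manifolds of negative scalar curvature with a cocompact connected group of isometries come from two familiar sources. Compact ones have a finite isometry group, by Bochner's theorem. At the opposite end are the Einstein solvmanifolds, namely simply connected solvable Lie groups with a left-invariant Einstein metric, whose structure was determined by Heber \cite{Heber} and Lauret \cite{Lauret:standard}. B\"ohm and Lafuente \cite{BL1} proved the Alekseevskii conjecture, by which these exhaust the homogeneous examples.

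They also conjectured that, beyond the homogeneous case, there are only products of the two kinds (see \cite{BL1,BL2}). For actions with a single orbit type, they showed in \cite{BL1} that the nilradical acts polarly and that its orbits are nilsolitons. In \cite{BL2} they proved the splitting when the group is unimodular, in which case the homogeneous factor is a symmetric space. The isometry group of a non-symmetric Einstein solvmanifold is not unimodular, and as far as we know the general case has remained open. Compactness of the quotient cannot be dropped, in view of the examples of cohomogeneity one in \cite{Thompson}.

The same question can be asked about expanding Ricci solitons, which we normalize by
\begin{equation}
\label{eqn:soliton}
\Ric+g+\tfrac12\Lie_\Xi g=0.
\end{equation}
Here too the two extremes are understood. Compact solutions are Einstein, and homogeneous ones are solvmanifolds by \cite{BL1} together with \cite{LafuenteLauret,Jablonski:algebraic}. The vector field $\Xi$ need not be a gradient, nor invariant under the group. Solitons with nilpotent symmetry over a closed base are studied in \cite{LafuenteThompson}, where under additional assumptions \eqref{eqn:soliton} is reduced to a system on the base.

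\smallskip

In this paper we prove the conjecture, in the more general form that applies to \eqref{eqn:soliton}. A complete expanding Ricci soliton with a cocompact connected group of isometries is the product of a solvmanifold and a compact Einstein manifold (Theorem~\ref{thm:main} and Corollary~\ref{cor:conjecture}). All metrics are positive definite and all manifolds are connected. The proof does not rely on the results quoted above.

We use the identity by which Conti and Rossi \cite{ContiRossi} obstruct indefinite Einstein metrics on nilpotent Lie groups. The Ricci operator of a nilpotent Lie algebra is a moment map, hence the derivative of the scalar curvature under gauge transformations. It is therefore orthogonal to all derivations, and an Einstein equation prescribes their traces. A similar constraint appears for the orbits of a nilpotent group of isometries. If their Ricci operator has the form $E-\id$, then $\Tr(ED)=\Tr D$ for every derivation $D$. In Section~\ref{sec:moment} we construct, for every metric, a positive operator $E$ that satisfies this constraint. Sections~\ref{sec:laplacian} and~\ref{sec:reduction} provide the means to integrate over the orbit space. In Section~\ref{sec:orbits} the constraint on traces makes two such integrals equal; this forces the Ricci operator of the orbits to be $E-\id$, and reduces \eqref{eqn:soliton} to an equation for a harmonic map into Euclidean space. The splitting is deduced from that equation in Section~\ref{sec:splitting}.

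Several of our tools are borrowed. The operator $E$ is the one introduced by Lauret \cite{Lauret:standard}, and the construction we give follows Kempf \cite{Kempf}. The weighted volume $b$ and the density $v$ are adapted from \cite{BL1}, and Lemma~\ref{lemma:perelman} is an elliptic version of a computation of Perelman \cite{Perelman}, whose use on solitons with abelian symmetry goes back to Lott \cite{Lott}. What is new is their combination in Proposition~\ref{prop:polar}, which allows for singular orbits and for the field $\Xi$, and the passage from there to a splitting.

The final section is about closed Einstein manifolds of negative scalar curvature. We show that, up to a finite cover, the continuous symmetries of the universal cover are accounted for by a locally symmetric factor (Theorem~\ref{thm:closed}). This is a Riemannian counterpart of the theorems of Nadel \cite{Nadel} and Frankel \cite{Frankel} on compact complex manifolds with ample canonical bundle.

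\section{The moment map and the optimal filtration}
\label{sec:moment}
In this section we collect the algebraic facts that we need. Let $\n$ be a real nilpotent Lie algebra of dimension $n$, with bracket $a\in\Lambda^2\n^*\otimes\n$. An endomorphism $X$ acts on $a$ by
\[Xa=X[\cdot,\cdot]-[X\cdot,\cdot]-[\cdot,X\cdot],\]
so derivations are characterized by $Xa=0$. Given a metric $h$ on $\n$ with orthonormal basis $\{e_i\}$, we set $\langle X,Y\rangle=\Tr(XY^*)$ and $|a|^2=\sum_{i,j}|[e_i,e_j]|^2$. The Ricci operator and scalar curvature of $h$ satisfy
\begin{equation}
\label{eqn:moment}
\langle\ric,X\rangle=\tfrac14\langle Xa,a\rangle,\qquad s=-\tfrac14|a|^2 .
\end{equation}
This is \cite[Theorem 3.8]{ContiRossi}; for positive definite metrics see also \cite{Heber,Lauret:standard}.

If $\Phi$ is a function on the space of metrics on $\n$ and $L$ is self-adjoint for $h$, we write $\Phi'(L)$ and $\Phi''(L)$ for the first two derivatives of $\Phi(h(e^{2tL}\cdot,\cdot))$ at $t=0$. For a subspace $V$ of $\n_\C$, extend $h$ to a Hermitian product, let $\pi_V$ be the orthogonal projection on $V$, and set
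\[u_V(h)=\tfrac12\log\det(h|_V),\]
the determinant being taken in a fixed basis of $V$. We identify real subspaces with their complexifications, and write $u=u_\n$. If an automorphism $\gamma$ preserves $V$, then $u_V(\gamma^*h)=u_V(h)+\log|\det\gamma|_V|$. In particular, $u_V$ is invariant under inner automorphisms when $V$ is an ideal.

\begin{lemma}
\label{lemma:derivatives}
For $L$ self-adjoint,
\begin{align*}
s'(L)&=-2\langle\ric,L\rangle, & s''(L)&=-|La|^2,\\
u_V'(L)&=\langle\pi_V,L\rangle, & u_V''(L)&=2|(\id-\pi_V)L\pi_V|^2.
\end{align*}
\end{lemma}
\begin{proof}
The metric $h(e^{2tL}\cdot,\cdot)$ has scalar curvature $-\frac14|e^{tL}a|^2$, so the first line follows from \eqref{eqn:moment}. The second follows from
\[\tfrac12\log\det(\pi_Ve^{2tL}|_V)=t\Tr(\pi_VL)+t^2\Tr\bigl(\pi_VL^2\pi_V-(\pi_VL\pi_V)^2\bigr)+O(t^3).\qedhere\]
\end{proof}

A basis $\{e_i\}$ of $\n$ and real weights $w_1,\dotsc,w_n$ define a filtration, with $\n_t$ spanned by the $e_i$ such that $w_i\geq t$; we say that the basis is \emph{adapted} to it. The filtration is \emph{admissible} if $[\n_t,\n_{t'}]\subset\n_{t+t'}$ for all $t,t'$. In terms of structure constants, this means that
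\begin{equation}
\label{eqn:admissible}
w_k\geq w_i+w_j\quad\text{whenever } a_{ij}^k\neq0.
\end{equation}

\begin{proposition}
\label{prop:optimal}
There is a unique admissible filtration that minimizes $\sum(w_i-1)^2$. It is preserved by all automorphisms of $\n$, and its weights are positive and satisfy $\sum w_i^2=\sum w_i$.
\end{proposition}
\begin{proof}
For each basis, \eqref{eqn:admissible} defines a closed convex cone in $\R^n$. Only finitely many cones arise in this way, so the minimum is attained. Any two filtrations have a common adapted basis, so the minimizer is unique by strict convexity; hence it is preserved by automorphisms. In any adapted basis,
\begin{equation}
\label{eqn:optimal}
\sum(w_i-1)y_i\geq0\quad\text{if $w+\epsilon y$ satisfies \eqref{eqn:admissible} for small $\epsilon>0$}.
\end{equation}
Taking $y=\pm w$ gives $\sum w_i^2=\sum w_i$.

Suppose that the associated graded Lie algebra $\gr\n$, which is nilpotent, contains a homogeneous element $z\neq0$ of degree $t\leq0$. Then $z$ is in the kernel of $\ad z$ but not in its image, for otherwise some inner derivation would have a nonzero eigenvalue. So $\ad z$ has a homogeneous Jordan basis in which $z$ forms a block by itself. To the elements $e,(\ad z)e,\dotsc,(\ad z)^me$ of each block, assign the numbers $y=-m,-m+2,\dotsc,m$. The resulting diagonal operator and $\ad z$ are part of an $\lie{sl}_2$-triple. The bracket of $\gr\n$ is annihilated by $\ad z$, so it is a sum of highest weight vectors. Thus $y_k\geq y_i+y_j$ for each nonzero structure constant of $\gr\n$. These inequalities still hold if we change the number assigned to $z$ from $0$ to $2$, because $\ad z$ raises $y$ by $2$.

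Lift the Jordan basis to an adapted basis of $\n$. The nonzero structure constants of $\gr\n$ correspond to the cases of equality in \eqref{eqn:admissible}, so \eqref{eqn:optimal} applies to $y$. However, the weights increase by $t$ along each block, giving
\[\sum(w_i-1)y_i=2(t-1)+t\sum_{\text{blocks}}\ \sum_{l=0}^m l(2l-m)<0.\]
This contradiction shows that the weights are positive.
\end{proof}

Let $0=t_0<t_1<\dots<t_r$, where $t_1,\dotsc,t_r$ are the distinct weights of this filtration. By positivity, each $\n_{t_j}$ is an ideal. We define
\[b=\sum_{j=1}^r(t_j-t_{j-1})u_{\n_{t_j}},\qquad E=\sum_{j=1}^r(t_j-t_{j-1})\pi_{\n_{t_j}},\qquad \sigma=\sum_i w_i.\]
In an adapted orthonormal basis, $E$ is the diagonal matrix with entries $w_i$.

\begin{corollary}
\label{cor:E}
For every metric on $\n$:
\begin{enumerate}[(i)]
\item $E$ is positive definite and $|E|^2=\Tr E=\sigma$;
\item $b'(L)=\langle E,L\rangle$ and $b''(L)\geq0$;
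\item $\langle\ric,E\rangle\geq0$;
\item $b-u$ is invariant under all automorphisms, and $\langle E,D\rangle=\Tr D$ for every derivation $D$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first two items follow from Proposition~\ref{prop:optimal} and Lemma~\ref{lemma:derivatives}. In an adapted orthonormal basis, \eqref{eqn:moment} reads
\[4\langle\ric,E\rangle=\sum_{i,j,k}(w_k-w_i-w_j)(a_{ij}^k)^2,\]
which proves (iii).

Given an automorphism $\gamma$, collect its generalized eigenspaces according to the logarithm $\lambda$ of the modulus of the eigenvalue. This defines a real grading of the Lie algebra $\n$. Each $\n_t$ is a graded subspace, being preserved by $\gamma$. Choose an adapted basis of homogeneous elements, with degrees $\lambda_i$. Then \eqref{eqn:optimal} applies to $y=\pm\lambda$, so
\[(b-u)(\gamma^*h)-(b-u)(h)=\sum(w_i-1)\lambda_i=0.\]
The last claim is obtained by differentiating along $\gamma=\exp tD$.
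\end{proof}

\section{Laplacians in the presence of nilpotent symmetry}
\label{sec:laplacian}
In this section we establish three local formulae. Let $\n$ be a nilpotent Lie algebra of Killing fields on $(M,g)$, linearly independent at each point. Locally, its orbits are the fibres of a Riemannian submersion $M\to P$. We identify functions on $P$ with $\n$-invariant functions on $M$, and vectors on $P$ with their horizontal lifts.

The vertical space at $p$ is identified with $\n$, which inherits a metric $h_p$. The Ricci operator of $h_p$ is that of the orbit at $p$. A function $\Phi$ of the metric that is invariant under inner automorphisms, such as $s$, $u$ or $b$, gives a function $\Phi(h_p)$ on $P$, which we also denote by $\Phi$. We identify symmetric tensors with self-adjoint operators, denote the vertical block of a tensor $T$ by $T^{\mathcal V}$, and regard $E$ as a tensor on $M$ that vanishes on horizontal vectors.

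For $Y$ horizontal and $K\in\n$, decompose $\nabla_YK=L_YK+A_YK$ into vertical and horizontal part. Then $L_Y$ is a shape operator of the orbit, and $Y(h)=2h(L_Y\cdot,\cdot)$. For a function $\eta$ on $P$ it follows that
\begin{equation}
\label{eqn:hessian}
(\nabla^2\eta)^{\mathcal V}=L_{\nabla\eta},\qquad \Delta\eta=\Delta_P\eta+\langle\nabla u,\nabla\eta\rangle.
\end{equation}
Given an orthonormal basis $\{Y_\alpha\}$ of the horizontal space, set $L_\alpha=L_{Y_\alpha}$ and $\mathcal A=\sum A_{Y_\alpha}^*A_{Y_\alpha}$. The operator $\mathcal A$ is positive semidefinite, and it vanishes identically if and only if the horizontal distribution is integrable.

For a function $\varphi$ on $M$ we use the notation
\[\dv_\varphi=e^{\varphi}\circ\dv\circ\, e^{-\varphi},\qquad\Delta_\varphi=\dv_\varphi\nabla,\qquad\Ric_\varphi=\Ric+\nabla^2\varphi.\]

\begin{lemma}
\label{lemma:laplacian}
If $\varphi$ is a function on $P$ and $\Phi$ is invariant under inner automorphisms, then
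\begin{equation}
\label{eqn:laplacian}
\Delta_\varphi\Phi=\Phi'\bigl(\ric-\Ric_\varphi^{\mathcal V}+\mathcal A\bigr)+\sum_\alpha\Phi''(L_\alpha).
\end{equation}
If $\mathcal A$ vanishes identically, then for $Y$ horizontal
\begin{equation}
\label{eqn:horizontal}
\Ric(Y,Y)=\Ric^P(Y,Y)-\nabla^2u(Y,Y)-|L_Y|^2.
\end{equation}
\end{lemma}
\begin{proof}
Along the geodesic tangent to $Y$, which is horizontal, write the metric on $\n$ as $h_p(\exp(2tL_Y+t^2Q_Y+O(t^3))\cdot,\cdot)$. Then
\[\nabla^2\Phi(Y,Y)=\Phi'(Q_Y)+\Phi''(L_Y).\]
Each $K\in\n$ is a Jacobi field along the geodesic. Differentiating $|K|^2$ twice, we get
\begin{equation}
\label{eqn:jacobi}
\langle Q_YK,K\rangle=-|L_YK|^2+|A_YK|^2-R(K,Y,Y,K).
\end{equation}
If $\{e_i\}$ is a vertical orthonormal basis, the Gauss equation gives
\[\sum_iR(K,e_i,e_i,K)=\langle\ric K,K\rangle-\langle L_{\nabla u}K,K\rangle+\sum_\alpha|L_\alpha K|^2.\]
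Combining the two,
\[\sum_\alpha Q_{Y_\alpha}+L_{\nabla u}=\ric-\Ric^{\mathcal V}+\mathcal A,\]
and \eqref{eqn:laplacian} follows from \eqref{eqn:hessian}.

When $\mathcal A=0$, horizontal planes have the same curvature in $M$ and $P$. Since $\Tr Q_Y=\nabla^2u(Y,Y)$, the trace of \eqref{eqn:jacobi} gives \eqref{eqn:horizontal}.
\end{proof}

The next lemma is where the traces of derivations enter.

\begin{lemma}
\label{lemma:traces}
Let $W$ be a vector field such that $\delta K=[K,W]$ lies in $\n$ for all $K\in\n$. Let $X$ be its projection to $P$, and let $U=\frac12\Lie_Wg$. Then
\[\dv W=\dv_PX+X(u)+\Tr\delta,\qquad\langle U,E\rangle=X(b)+\Tr\delta.\]
\end{lemma}
\begin{proof}
The horizontal block of $U$ is $\frac12\Lie_Xg_P$. For $K,K'\in\n$,
\[2U(K,K')=W\langle K,K'\rangle+\langle\delta K,K'\rangle+\langle K,\delta K'\rangle.\]
Let $Z\in\n$ agree with the vertical part of $W$ at $p$. Since $Z$ is a Killing field, $U^{\mathcal V}-L_X$ is at $p$ the self-adjoint part of the derivation $\delta+\ad Z$, whose trace is $\Tr\delta$. It now suffices to pair with the identity and with $E$, using Corollary~\ref{cor:E}(ii) and (iv).
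\end{proof}

\begin{lemma}
\label{lemma:perelman}
On any Riemannian manifold, $R_\varphi=\scal+2\Delta\varphi-|\nabla\varphi|^2$ satisfies
\begin{equation}
\label{eqn:bianchi}
\dv_\varphi\Ric_\varphi=\tfrac12dR_\varphi.
\end{equation}
If $\dv_\varphi W$ is constant and $U=\frac12\Lie_Wg$ equals $\Ric_\varphi+g$, then
\[|U|^2-\Tr U=\tfrac12\Delta_\varphi R_\varphi-\Delta_\varphi\varphi-\tfrac12W(R_\varphi).\]
\end{lemma}
\begin{proof}
Equation \eqref{eqn:bianchi} follows from the contracted Bianchi identity and from $\dv\nabla^2\varphi=d\Delta\varphi+\Ric(\nabla\varphi)$. Commuting derivatives,
\[\nabla^j\nabla_iW_j-(\nabla^j\varphi)\nabla_iW_j=\nabla_i\dv_\varphi W+\Ric_\varphi(W)_i=\Ric_\varphi(W)_i.\]
Apply $\dv_\varphi$ to both sides. The skew-symmetric part of $\nabla W$ does not contribute, because $\dv_\varphi\dv_\varphi$ vanishes on two-forms. Therefore
\[\dv_\varphi\dv_\varphi U=\tfrac12W(R_\varphi)+\langle\Ric_\varphi,U\rangle.\]
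To conclude, observe that $\dv_\varphi U=\frac12dR_\varphi-d\varphi$ and $\langle\Ric_\varphi,U\rangle=|U|^2-\Tr U$.
\end{proof}

\section{Reduction to a solvable group}
\label{sec:reduction}
In this section and the next two, $(M,g)$ is a complete solution of \eqref{eqn:soliton}, and $H$ is a closed subgroup of $\Isom(M)$ such that $M/H$ is compact. We regard its Lie algebra $\lie h$ as an algebra of Killing fields, denote identity components by a subscript $0$, and assume that one of the following holds:
\begin{enumerate}[\bf a.]
\item $H=\Isom(M)_0$;
\item $\Xi=0$ and $\Ad(H)=\Ad(H_0)$.
\end{enumerate}
The second case will be needed in Section~\ref{sec:closed}. In both cases $H=H_0C$, where $C$ is the kernel of $\Ad$. We denote by $\lie r$ the radical of $\lie h$.

\begin{lemma}
\label{lemma:reduction}
There is a closed subgroup $G=FC$ of $H$, with $M/G$ compact and $F=G_0$ solvable, such that:
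\begin{enumerate}[(i)]
\item $\lie f$ contains $\lie r$, and $\lie f/\lie r$ is the solvable part of an Iwasawa decomposition of $\lie h/\lie r$;
\item the nilradical $N$ of $F$ is simply connected;
\item after adding a Killing field to $\Xi$, we have $\gamma_*\Xi-\Xi\in\n$ for all $\gamma\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The connected Lie group $H/C$ has a faithful representation, so its Levi subgroups have finite centre, and so does the quotient by its radical. The solvable Iwasawa subgroup of this quotient is therefore closed and cocompact. Its preimage $G$ in $H$ is closed and cocompact, has the form $FC$, and satisfies (i).

Item (iii) is trivial in case \textbf{b}. In case \textbf{a}, \eqref{eqn:soliton} shows that $\gamma_*\Xi-\Xi$ is a Killing field for all $\gamma\in H$, so $[\Xi,\cdot]$ is a derivation of $\lie h$. By Whitehead's lemma, we can add a Killing field to $\Xi$ so that it commutes with a Levi subalgebra. Derivations map $\lie r$ into the nilradical of $\lie h$, so this nilradical contains $[\Xi,\lie h]$. Since $H$ is connected, it also contains each $\gamma_*\Xi-\Xi$. Being a nilpotent ideal of $\lie f$, it is contained in $\n$.

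The maximal compact subgroup $T$ of $N$ is a central torus. It is normalized by the connected group $F$, hence central in $G$. Averaging $\Xi$ over $T$ changes it by an element of $\n$, so we may assume that $\Xi$ commutes with every $Z$ in the Lie algebra of $T$. The function $|Z|^2$ is $G$-invariant, so it has a maximum. Bochner's formula and \eqref{eqn:soliton} give
\[\tfrac12\Delta|Z|^2=|\nabla Z|^2-\Ric(Z,Z)=|\nabla Z|^2+|Z|^2+\tfrac12\Xi(|Z|^2),\]
so the maximum is zero. Thus $T$ is trivial, which proves (ii).
\end{proof}

The group $N$ is closed and has no nontrivial compact subgroup, so it acts freely and properly. Hence $P=M/N$ is a complete Riemannian manifold, even if $G$ has singular orbits. The group $G/N$ acts on $P$ properly and cocompactly by isometries. Its adjoint representation is trivial, because $[\lie f,\lie f]\subset\n$; in particular it is unimodular. From now on, \emph{invariant} means $G$-invariant. By Lemma~\ref{lemma:reduction}(iii), $\Xi$ projects to an invariant vector field $\bar\Xi$ on $P$. The functions $u$ and $b$ change by constants under $G$, so their gradients are invariant.

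Choose a compactly supported smooth function $c\geq0$ on $P$ whose average $\bar c(p)=\int_{G/N}c(\gamma p)\,d\gamma$ is identically one. For $\eta$ invariant, set $I(\eta)=\int_Pc\,\eta$. By unimodularity,
\begin{equation}
\label{eqn:average}
\int_P\zeta\eta=I(\bar\zeta\eta)
\end{equation}
for every compactly supported $\zeta$. If $Y$ is an invariant vector field, then $Y(c)$ has average $Y(\bar c)=0$, so that
\begin{equation}
\label{eqn:stokes}
I(\dv_PY)=-\int_PY(c)=0.
\end{equation}

\begin{lemma}
\label{lemma:density}
There is a positive invariant function $v$ on $P$ such that $I(v)=1$ and the vector field $X=\nabla u-\nabla\log v-\bar\Xi$ satisfies $\dv_P(vX)=0$.
\end{lemma}
\begin{proof}
We use an argument of Gauduchon \cite{Gauduchon}. By \eqref{eqn:stokes}, the operators
\[\mathcal D\eta=\Delta_P\eta+(\nabla u-\bar\Xi)(\eta),\qquad\mathcal D^*v=\Delta_Pv-\dv_P\bigl(v(\nabla u-\bar\Xi)\bigr)\]
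on invariant functions are formally adjoint relative to $I$. By \eqref{eqn:average}, the Sobolev norms defined by $I$ are equivalent to those on any relatively compact open set containing the support of $c$, and invariant weak solutions may be tested against invariant functions only. So Rellich's theorem, elliptic regularity and the Fredholm alternative hold as on a closed manifold.

By the strong maximum principle, the kernel of $\mathcal D$ consists of the constants. Hence the kernel of $\mathcal D^*$ is spanned by one function $v$, and the image of $\mathcal D$ is defined by $I(v\eta)=0$. If $v$ changed sign, we would have $I(ve^{tv})=0$ for some real $t$, so $\mathcal D\eta=e^{tv}$ would have an invariant solution. This is impossible at a maximum of $\eta$. Thus we can assume $v\geq0$ and $I(v)=1$, and $v>0$ by the strong maximum principle.
\end{proof}

We now fix the notation
\[f=-\log v,\qquad\varphi=u+f,\qquad W=\nabla\varphi-\Xi,\qquad\int\eta\,d\nu=I(v\eta).\]
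The projection of $W$ to $P$ is $X$, and by \eqref{eqn:soliton} the tensor
\[U=\tfrac12\Lie_Wg=\Ric_\varphi+g\]
is invariant. By \eqref{eqn:hessian}, on functions on $P$ the operator $\Delta_\varphi$ of $M$ equals $v^{-1}\dv_P(v\nabla\cdot)$, which is the operator $\Delta_f$ of $P$. Thus \eqref{eqn:stokes} gives
\begin{equation}
\label{eqn:integrals}
\int\Delta_\varphi\eta\,d\nu=0\ \text{ if $\nabla\eta$ is invariant},\qquad\int X(\eta)\,d\nu=0\ \text{ if $\eta$ is invariant}.
\end{equation}

\section{The orbits of the nilradical}
\label{sec:orbits}
In this section we determine the geometry of the submersion $M\to P$ by integrating \eqref{eqn:laplacian} for different choices of $\Phi$.

\begin{proposition}
\label{prop:polar}
We have $U=E$, $\mathcal A=0$ and $\langle\ric,E\rangle=0$.
\end{proposition}
\begin{proof}
Lemma~\ref{lemma:traces} applies to $W$, by Lemma~\ref{lemma:reduction}(iii). Writing $\tau=\Tr\delta$,
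\[\dv_\varphi W=\dv_PX+X(u-\varphi)+\tau=v^{-1}\dv_P(vX)+\tau=\tau.\]
Consequently
\[\Tr U=X(\varphi)+\tau,\qquad\langle U,E\rangle=X(b)+\tau.\]
The difference $\varphi-b=f+(u-b)$ is invariant by Corollary~\ref{cor:E}(iv), so these two functions have the same integral by \eqref{eqn:integrals}. Since $R_\varphi$ and $\nabla\varphi$ are invariant, Lemma~\ref{lemma:perelman} and \eqref{eqn:integrals} show that $|U|^2$ has this integral as well. Using $|E|^2=\sigma$, we obtain
\begin{equation}
\label{eqn:first}
\int|U-E|^2d\nu=\sigma-\int\langle U,E\rangle\,d\nu.
\end{equation}
On the other hand, \eqref{eqn:laplacian} with $\Phi=b$ reads
\[\Delta_\varphi b=\sigma-\langle U,E\rangle+\langle\ric,E\rangle+\langle\mathcal A,E\rangle+\sum_\alpha b''(L_\alpha).\]
Integrating and comparing with \eqref{eqn:first},
\[\int\Bigl(|U-E|^2+\langle\ric,E\rangle+\langle\mathcal A,E\rangle+\sum_\alpha b''(L_\alpha)\Bigr)d\nu=0.\]
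By Corollary~\ref{cor:E} each term is nonnegative, hence zero. As $E$ is positive definite on vertical vectors, $\mathcal A=0$.
\end{proof}

\begin{proposition}
\label{prop:nilsoliton}
The orbits of $N$ satisfy $\ric=E-\id$.
\end{proposition}
\begin{proof}
Set $\Theta=\ric+\id-E$. By Proposition~\ref{prop:polar}, \eqref{eqn:laplacian} becomes
\begin{equation}
\label{eqn:theta}
\Delta_\varphi\Phi=\Phi'(\Theta)+\sum_\alpha\Phi''(L_\alpha),
\end{equation}
and $\langle E,\Theta\rangle=\Tr E-|E|^2=0$. Taking $\Phi=u$ and $\Phi=s$ and using Lemma~\ref{lemma:derivatives},
\[\int\Tr\Theta\,d\nu=0,\qquad2\int\langle\ric,\Theta\rangle\,d\nu=-\int\sum_\alpha|L_\alpha a|^2d\nu\leq0.\]
Hence $|\Theta|^2=\langle\ric,\Theta\rangle+\Tr\Theta-\langle E,\Theta\rangle$ has nonpositive integral.
\end{proof}

We can now use the fact that $F$ is solvable to diagonalize all the shape operators at once.

\begin{proposition}
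\label{prop:diagonal}
There are a map $x\colon P\to\R^n$ and a homomorphism $\rho\colon G\to\R^n$, trivial on $N$ and $C$, such that $x\circ\gamma=x+\rho(\gamma)$ for all $\gamma\in G$ and
\begin{equation}
\label{eqn:reduced}
\Delta_fx=0,\qquad\Ric^P_f(Y,Y)=-|Y|^2+|dx(Y)|^2,\qquad|L_Y|=|dx(Y)|.
\end{equation}
\end{proposition}
\begin{proof}
By Lie's theorem there is a complete flag $0=V_0\subset V_1\subset\dots\subset V_n=\n_\C$ preserved by $\ad\lie f$, and so by $\Ad(G)$. Each $u_{V_j}$ is a function on $P$ that changes by a constant under each element of $G$, and is invariant under $C$. Since $\Theta=0$, \eqref{eqn:theta} gives
\[\Delta_\varphi u_{V_j}=2\sum_\alpha|(\id-\pi_{V_j})L_\alpha\pi_{V_j}|^2.\]
By \eqref{eqn:integrals} both sides vanish. So the self-adjoint operator $L_Y$ preserves the flag, and is diagonal in a unitary basis adapted to it. Its eigenvalues are $dx_j(Y)$, where $x_j=u_{V_j}-u_{V_{j-1}}$. This proves all the claims except the formula for the Ricci tensor. For that, observe that $U(Y,Y)=E(Y,Y)=0$ for $Y$ horizontal, and substitute \eqref{eqn:horizontal} into $U=\Ric+\nabla^2u+\nabla^2f+g$.
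\end{proof}

\section{The splitting}
\label{sec:splitting}
In this section we split first $P$ and then $M$. Denote by $\lie b$ the linear subspace $\rho(G)=\rho(F)$ of $\R^n$.

\begin{lemma}
\label{lemma:base}
The manifold $P$ is a Riemannian product $\lie b\times B$, where $\Ric^B=-g_B$. Each $\gamma\in F$ acts by translation by $\rho(\gamma)$ on $\lie b$ and trivially on $B$, and $L_Y=0$ for $Y$ tangent to $B$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}
\label{eqn:lipschitz}
|dx(Y)|\leq|Y|\quad\text{for all }Y.
\end{equation}
Since $dx$ is invariant, $|\nabla\langle x,\xi\rangle|^2$ attains a maximum $\lambda$ as a function of the point and of the unit vector $\xi\in\R^n$. Let $\eta=\langle x,\xi\rangle$ for a maximizing $\xi$. At the maximum point $|dx(\nabla\eta)|\geq|\nabla\eta|^2=\lambda$, so Bochner's formula and \eqref{eqn:reduced} give
\[0\geq\tfrac12\Delta_f|\nabla\eta|^2\geq\Ric_f^P(\nabla\eta,\nabla\eta)\geq-\lambda+\lambda^2.\]
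Thus $\lambda\leq1$, which is \eqref{eqn:lipschitz}.

Now let $K\in\lie f$ project to $\bar K$ on $P$. This is an invariant Killing field, because the adjoint representation of $G/N$ is trivial. Moreover $\bar K(f)=0$, and $dx(\bar K)$ is the constant $\rho_*(K)$. Bochner's formula for Killing fields gives
\[\tfrac12\Delta_f|\bar K|^2=|\nabla\bar K|^2-\Ric^P_f(\bar K,\bar K)=|\nabla\bar K|^2+|\bar K|^2-|dx(\bar K)|^2.\]
Integrating and using \eqref{eqn:lipschitz}, we see that $\bar K$ is parallel and $|dx(\bar K)|=|\bar K|$. By \eqref{eqn:lipschitz} again, $\bar K$ is fixed by $(dx)^*dx$, that is
\[\bar K=\nabla\langle x,\rho_*(K)\rangle,\qquad|\bar K|=|\rho_*(K)|.\]
The component of $x$ orthogonal to $\lie b$ is invariant and $\Delta_f$-harmonic, so it is constant, and we can subtract it. Then $x\colon P\to\lie b$ is a Riemannian submersion whose components have parallel gradients. The flows of these gradients identify $P$ with $\lie b\times B$, where $B=x^{-1}(0)$, and $F$ acts as stated. By \eqref{eqn:reduced}, $L_Y=0$ on $TB$.

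Being invariant, $f$ is a function on $B$ that attains its extrema, and $\Ric^B_f=-g_B$. By \eqref{eqn:bianchi} on $B$, the function $\scal_B+2\Delta f-|\nabla f|^2-2f$ is constant, and so is $\scal_B+\Delta f$. Therefore $\Delta_ff=2f+k$ for a constant $k$. Evaluating at the extrema gives $2\max f+k\leq0\leq2\min f+k$, so $f$ is constant.
\end{proof}

Choose a subspace $\lie s$ with $\n\subset\lie s\subset\lie f$ such that $\rho_*\colon\lie s/\n\to\lie b$ is an isomorphism. It is an ideal of $\lie f$; let $S$ be the corresponding connected subgroup. The map $S/N\to\lie b$ is a covering, hence an isomorphism. So $S$ is a simply connected solvable Lie group that acts freely on $M$. Its orbits are the preimages of the sets $\lie b\times\{q\}$, and coincide with those of $F$.

\begin{proposition}
\label{prop:product}
The manifold $M$ is a Riemannian product $S\times B$, where the metric on $S$ is left-invariant and $\Ric^B=-g_B$. The group $H_0$ acts transitively on the first factor and trivially on the second.
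\end{proposition}
\begin{proof}
The orthogonal complement of the $S$-orbits is the horizontal lift of $TB$. It is integrable, because $\mathcal A=0$; let $B'$ be a leaf.

We claim that $\langle K,K'\rangle$ is constant on $B'$ for $K,K'\in\lie s$. Let $Y$ be the horizontal lift of a vector field on $B$. It is $S$-invariant, so it commutes with $K$. It also commutes with the horizontal part $\bar K$ of $K$, because $\mathcal A=0$ and the two fields commute on $P$. Hence it commutes with the vertical part of $K$. Since $L_Y=0$, the flow of $Y$ preserves the metric on vertical vectors, while $\langle\bar K,\bar K'\rangle$ is constant. This proves the claim.

It follows that
\[\Psi\colon S\times B'\to M,\qquad\Psi(\gamma,q)=\gamma q\]
is a local isometry, for the product of a left-invariant metric and the metric of $B'$. Both factors are complete, so $\Psi$ is a covering. To prove that it is injective, suppose that $\gamma\in S$ preserves $B'$. As $x$ is constant on $B'$, we have $\gamma=\exp Z$ with $Z\in\n$. By the claim, the unipotent operator $\Ad\gamma$ is orthogonal on $\lie s$. So it is the identity, $Z$ is central in $\lie s$, and $|Z|$ is constant on $M$.

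Lift $W$ to $S\times B'$, with components $W_1$ and $W_2$. By Lemma~\ref{lemma:reduction}(iii), $W_2$ does not depend on the variable in $S$. The tensor $\frac12\Lie_Wg=E$ has no mixed components, so $W_1$ does not depend on the variable in $B'$. The lift is preserved by the deck transformation $(\gamma',q)\mapsto(\gamma'\gamma^{-1},\gamma q)$. Since $\gamma$ is central, $W_1$ is preserved by left translation by $\gamma$, and so $\gamma_*W=W$. On the other hand, $[Z,W]\in\n$ commutes with $Z$, so $\gamma_*W=W-[Z,W]$. Thus $[Z,W]=0$, and
\[2E(Z,Z)=(\Lie_Wg)(Z,Z)=W(|Z|^2)=0.\]
Hence $Z=0$. So $\Psi$ is an isometry, and $B'\cong M/S=B$.

Since $\Ric^B=-g_B$, the distribution $TB$ is a sum of non-flat irreducible factors in the de Rham decomposition of the universal cover. It is therefore preserved by $H_0$. It is also preserved by $C$, which centralizes $S$. Thus each $K\in\lie h$ is the sum of a Killing field of $S$ and a Killing field $K_B$ of $B$. The homomorphism $K\mapsto K_B$ vanishes on $\lie f$, so its image $\lie q$ is a compact semisimple Lie algebra by Lemma~\ref{lemma:reduction}(i). Let $\{K_i\}$ be a basis of $\lie q$, orthonormal for the opposite of the Killing form. Then $\eta=\sum|K_i|^2$ is $H$-invariant, so it has a maximum, and Bochner's formula gives $\Delta\eta\geq2\eta$. Hence $\lie q=0$.
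\end{proof}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
Let $(M,g)$ be a complete expanding Ricci soliton on which a connected Lie group acts isometrically and cocompactly. Then $M$ is isometric to $S\times B$, where $S$ is a simply connected solvable Lie group with a left-invariant expanding Ricci soliton metric, and $B$ is a compact Einstein manifold with negative Einstein constant. Either factor may be a point. The orbits of $\Isom(M)_0$ are the submanifolds $S\times\{q\}$.
\end{theorem}
\begin{proof}
Rescale the metric so that \eqref{eqn:soliton} holds. The group $H=\Isom(M)_0$ acts cocompactly, so Proposition~\ref{prop:product} applies, and $B=M/H$ is compact. Restricting \eqref{eqn:soliton} to the totally geodesic submanifold $S\times\{q\}$ shows that $S$ is a soliton, relative to the tangential part of $\Xi$.
\end{proof}

Taking $\Xi=0$, we obtain the conjecture of B\"ohm and Lafuente.

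\begin{corollary}
\label{cor:conjecture}
A complete Einstein manifold of negative scalar curvature on which a connected Lie group acts isometrically and cocompactly is isometric to the product of an Einstein solvmanifold and a compact Einstein manifold.
\end{corollary}

\begin{remark}
If $M$ is homogeneous, then $B$ is a point. So the argument also gives a proof of the Alekseevskii conjecture \cite{BL1} and of its version for solitons.
\end{remark}

\section{Closed Einstein manifolds}
\label{sec:closed}
In this section we consider the universal cover of a closed Einstein manifold, where the group that acts cocompactly is not connected. We first exclude a nontrivial radical, by an argument modelled on the unimodular case of \cite{BL1,BL2}.

\begin{lemma}
\label{lemma:semisimple}
Let $M$ be the universal cover of a closed manifold with $\Ric=-g$. Then the Lie algebra of $\Isom(M)$ is semisimple or zero.
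\end{lemma}
\begin{proof}
Let $\lie r$ and $\n$ be its radical and nilradical, and suppose that $\n\neq0$. The group $\Isom(M)$ contains the deck group as a cocompact lattice, so it is unimodular. For each isometry $\gamma$, the automorphism $\Ad\gamma$ preserves the Killing form of the quotient by $\lie r$. It also acts on $\lie r/\n$ with finite order, because it permutes the weights of $\lie r$ on $\lie r_\C$, whose common kernel is $\n$. Therefore $|\det\Ad\gamma|_\n|=1$.

The isotropy subgroups of the corresponding closed nilpotent group are compact, hence contained in its maximal torus. This torus acts effectively, so it has a free orbit. Thus the open set $M_0$ where the Killing fields in $\n$ are pointwise independent is not empty. On $M_0$ the function $u$ is invariant under $\Isom(M)$, and so is $b$ by Corollary~\ref{cor:E}(iv).

Now $e^b$ is a product of positive powers of Gram determinants, including that of $\n$. It therefore extends to a continuous function on $M$ that vanishes outside $M_0$. By cocompactness, $b$ has a maximum in $M_0$. However, \eqref{eqn:laplacian} with $\varphi=0$ and Corollary~\ref{cor:E} give
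\[\Delta b=\sigma+\langle\ric,E\rangle+\langle\mathcal A,E\rangle+\sum_\alpha b''(L_\alpha)\geq\sigma>0,\]
a contradiction.
\end{proof}

\begin{theorem}
\label{thm:closed}
Every closed Einstein manifold of negative scalar curvature has a finite cover that is a Riemannian product $M_1\times M_2$, where $M_1$ is locally symmetric of noncompact type and the universal cover of $M_2$ has discrete isometry group. Either factor may be a point.
\end{theorem}
\begin{proof}
Let $M$ be the universal cover, with deck group $\Gamma$. By Lemma~\ref{lemma:semisimple}, the isometries that act on Killing fields by inner automorphisms form an open subgroup $H$ of finite index in $\Isom(M)$. We are then in case \textbf{b} of Section~\ref{sec:reduction}, so $M=S\times B$ as in Proposition~\ref{prop:product}. Since $H_0=\Isom(M)_0$ acts trivially on $B$, the group $\Isom(B)$ is discrete and $H_0=\Isom(S)_0$.

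Write $S=H_0/K$, where $K$ is compact, and connected because $S$ is simply connected. We have $\dim S\leq\dim\lie f$, and $\lie f$ is the solvable part of an Iwasawa decomposition of $\lie h$. So the Lie algebra of $K$ is a maximal compactly embedded subalgebra. Hence $S$ is a symmetric space of noncompact type, and $H_0$ has trivial centre and no compact factors.

All isometries of $M$ permute the $H_0$-orbits, so $\Isom(M)=\Isom(S)\times\Isom(B)$. Passing to a subgroup of finite index, we can assume that $\Gamma\subset H_0\times\Isom(B)$. Since $H_0$ is open in this product, $\Gamma_1=\Gamma\cap H_0$ is a cocompact lattice in $H_0$. It is normalized by the projection of $\Gamma$ to $H_0$. By Borel's density theorem, the normalizer of $\Gamma_1$ is discrete \cite[Chapter V]{Raghunathan}, so it contains $\Gamma_1$ with finite index. Setting $\Gamma_2=\Gamma\cap\Isom(B)$, it follows that $\Gamma_1\times\Gamma_2$ has finite index in $\Gamma$. We take $M_1=S/\Gamma_1$ and $M_2=B/\Gamma_2$.
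\end{proof}

\begin{remark}
Theorem~\ref{thm:closed} fails for indefinite metrics. The $8$-dimensional nilpotent Lie group of \cite[Section 5]{ContiRossi} has a cocompact lattice, and carries left-invariant Einstein metrics of nonzero scalar curvature that are not locally symmetric. The identity \eqref{eqn:moment} holds in every signature, but the inequality $\langle\ric,E\rangle\geq0$ that we derived from it depends on positive definiteness.
\end{remark}

\end{document}
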